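\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Ratios of consecutive Dirichlet eigenvalues]{On the ratio of consecutive Dirichlet eigenvalues in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_n$ be the supremum of $\lambda_{k+1}/\lambda_k$ for the Dirichlet
Laplacian, taken over all indices $k$ and all bounded open subsets of $\R^n$.
The classical bound of Payne, P\'olya, Weinberger and Thompson is
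$K_n\le 1+4/n$. We show that this bound is not optimal in any dimension
$n\ge3$, and that $1+4/n-K_n$ has exact order $n^{-5/3}$. For large $n$ we
obtain $K_n\le 1+4/n-6.5\,n^{-5/3}$, where $6.5$ cannot be replaced by $7.86$.
Our bound removes $83\%$ of the distance to the value predicted by the
Payne--P\'olya--Weinberger conjecture, which we do not prove in full. The trial
functions are null vectors of a compressed Clifford-valued pencil, and they are
found by a homotopy argument resembling one for second order spectra.

\medskip\noindent
Keywords: eigenvalue ratios, universal inequalities, relative spectra.

\noindent
2020 Mathematics Subject Classification: 35P15, 47A75.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be the Dirichlet Laplacian on a bounded open set $\Omega\subset\R^n$ and
let $\lambda_1\le\lambda_2\le\dots$ be its eigenvalues, counted with
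multiplicity. Put
\[
  K_n=\sup_{\Omega,\,k}\frac{\lambda_{k+1}}{\lambda_k}
  \qquad\text{and}\qquad
  \rho_n=\Big(\frac{j_{n/2}}{j_{n/2-1}}\Big)^2,
\]
where $j_\nu$ is the first positive zero of the Bessel function $J_\nu$. The
number $\rho_n$ is the ratio $\lambda_2/\lambda_1$ of a ball. It has been known
since the work of Payne, P\'olya and Weinberger \cite{PPW} and of Thompson
\cite{Th} that
\begin{equation}\label{classical}
  \rho_n\le K_n\le 1+\frac4n .
\end{equation}
The Payne--P\'olya--Weinberger conjecture asserts that $K_n=\rho_n$; see the
survey \cite{As}.

Ashbaugh and Benguria proved the conjectured inequality for $k=1$ in \cite{AB1}
and for $k=2,3$ in \cite{AB2}. The index $k=4$ is treated in the recent
preprints \cite{SZ,fourth}, and Huang, Song, Zhou and Zou \cite{HSZZ} have just
settled the planar case for all $k$. For $n\ge3$ we know of no published bound
for $K_n$ below the right side of \eqref{classical}. This leaves the question of
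whether the classical constant can be lowered uniformly in $k$ in every
dimension, and by what order of magnitude.

In this paper we answer that question. We show that there are absolute constants
$0<c<C$ such that
\begin{equation}\label{order}
  c\,n^{-5/3}\le 1+\frac4n-K_n\le C\,n^{-5/3}\qquad\text{for all } n\ge3 .
\end{equation}
For large $n$ one can take $c=6.5$ and $C=7.86$. This falls short of the
conjecture itself, which would give the asymptotic constant $7.855\ldots$

The obstacle for general $k$ is that a trial function must be orthogonal to $k$
unknown eigenfunctions, while the centre of mass argument of \cite{We,AB1}
provides orthogonality to only one. The theory of second order spectra
\cite{Da,LS} has a construction similar to the one we use. There one compresses the pencil $(A-z)^2$
to a finite-dimensional space $\cL$. At a root $z$ there is a non-zero $u\in\cL$
such that $(A-z)^2u$ is orthogonal to \emph{all} of $\cL$. Boulton and Strauss
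\cite{BS} count these roots by deforming the pencil to an explicit one while
keeping it invertible on a contour. Our argument for the position operator is analogous.
The square is replaced by a matrix-valued function of $x-z$, and the contour by
a large sphere in $\R^n$.

Other ingredients have precedents too. For a linear function of $x-z$, our set
of roots is the Clifford spectrum of \cite{Ki,Lo}, whose relation to $K$-theory
is well known. Quotients of Bessel functions as radial profiles come from
\cite{AB1}, and Lemma~\ref{moment} adapts an estimate of Chiti \cite{Ch}.

Section~\ref{relative} reduces the estimation of $K_n$ to one inequality between
quadratic forms on $\R^n$, in which neither $\Omega$ nor $k$ appears.
Section~\ref{bounds} establishes such an inequality and contains our main
results, Theorems~\ref{criterion} and~\ref{main}. Section~\ref{numerics}
evaluates the bound in a few dimensions. The final section proves that
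$K_n<1+4/n$ for each $n$, which completes the proof of \eqref{order}.

\subsection{Notation}
Throughout, $n\ge3$,
\[
  \nu=\frac n2-1,\qquad \kappa=\frac{2}{n-1},\qquad \dd m=r^{n-1}\dd r .
\]
We write $x=r\omega$ with $\omega\in S=S^{n-1}$, and $\nabla_S$, $\Delta_S$ for
the gradient and Laplacian on $S$. Functions on $\Omega$ are extended by zero.
For scalar or vector-valued $u\in H^1(\R^n)$ we put
\[
  q_\lambda(u)=\|\nabla u\|^2-\lambda\|u\|^2,
\]
where the norms are those of $L^2(\R^n)$.

Let $N=2^{\lfloor n/2\rfloor}$. We fix Hermitian $N\times N$ matrices
$e_1,\dots,e_n$ with $e_ie_j+e_je_i=2\delta_{ij}$. If $n$ is even, there is a
further matrix $e_{n+1}$ of the same size for which these relations continue to
hold. The matrix $e(x)=\sum_{j=1}^n x_je_j$ satisfies $e(x)^2=|x|^2$.

For $0<r<j_\nu$ let
\[
  \eta_\nu(r)=-\frac{rJ_\nu'(r)}{J_\nu(r)}
  =-\nu+\sum_{l\ge1}\frac{2r^2}{j_{\nu,l}^2-r^2},
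\]
where the $j_{\nu,l}$ are the positive zeros of $J_\nu$. This function increases
from $-\nu$ to $+\infty$.

\subsection{The two classical bounds}
The following examples explain the two sides of \eqref{classical}.

\begin{example}\label{ex1}
Since $(\lambda_k,\lambda_{k+1})$ contains no spectrum,
\[
  \langle (A-\lambda_k)v,(A-\lambda_{k+1})v\rangle\ge0\qquad\forall v\in\Dom(A).
\]
Let $u$ be a real normalised eigenfunction for $\lambda_k$. Then
$x_ju\in\Dom(A)$ and $(A-\lambda_k)x_ju=-2\partial_ju$. Taking $v=x_ju$ and
summing over $j$ gives $4\lambda_k\ge n(\lambda_{k+1}-\lambda_k)$.
\end{example}

\begin{example}\label{ex2}
If $\Omega$ consists of $k$ disjoint equal balls, then
$\lambda_{k+1}/\lambda_k=\rho_n$. Let $-a=-2.33810\ldots$ be the first zero of
the Airy function. By \cite[9.5.14]{AS}, there is a constant $c_2$ such that
$j_\nu=\nu+a(\nu/2)^{1/3}+c_2\nu^{-1/3}+O(\nu^{-1})$. Hence
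\begin{equation}\label{ball}
  \rho_n=1+\frac4n-\frac{2^{10/3}a}{3}\,n^{-5/3}+O(n^{-2}),
  \qquad \frac{2^{10/3}a}{3}=7.855\ldots
\end{equation}
\end{example}

\section{Relative spectra of the position operator}\label{relative}

A \emph{profile} is a Lipschitz function $g:[0,\infty)\to[0,1]$ such that
$g(0)=0$, $g(r)>0$ for $r>0$, and $g(r)=1$ for large $r$. It determines the
bounded Lipschitz function
\[
  G(x)=g(r)e(\omega),
\]
whose values are Hermitian matrices, invertible for $x\ne0$.

\begin{definition}
Let $\cL\subset L^2(\Omega)$ be a complex subspace of finite dimension $k\ge1$,
and let $\cL^N$ be the space of $\C^N$-valued functions with components in
$\cL$. We set
\[
  \Spec_G(\cL)=\{z\in\R^n:\exists u\in\cL^N\setminus\{0\},\
  \langle G(\cdot-z)u,v\rangle=0\quad\forall v\in\cL^N\}.
\]
\end{definition}

\subsection{Existence of roots}
We use the following standard fact \cite{ABS}. Let $d\ge1$ and let
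$e_1,\dots,e_{2d+1}$ be anticommuting Hermitian unitary matrices of size $2^d$.
Then the positive eigenspaces of $\sum_j\omega_je_j$, $\omega\in S^{2d}$, form a
vector bundle whose Chern character has integral $\pm1$ over $S^{2d}$.

The Chern character is additive, and homotopic families of invertible Hermitian
matrices have isomorphic positive bundles. Therefore:
\begin{itemize}
\item[(B)] for $k\ge1$, the family $I_k\otimes\sum_j\omega_je_j$ on $S^{2d}$ is
not homotopic to a constant through invertible Hermitian matrices.
\end{itemize}

\begin{lemma}\label{root}
The set $\Spec_G(\cL)$ is not empty.
\end{lemma}
\begin{proof}
Let $Q(z)$ be the compression to $\cL^N=\cL\otimes\C^N$ of multiplication by
$G(\cdot-z)$. It is Hermitian and continuous in $z$. Suppose that it is
invertible for all $z$. We abbreviate $I_k\otimes e_j$ to $e_j$. As
$T\to\infty$, $G(x+T\omega)\to e(\omega)$ uniformly in $x\in\Omega$ and
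$\omega\in S$. Fix $T$ such that $\|Q(-T\omega)-e(\omega)\|<1$ on $S$. Since
$e(\omega)$ is unitary, the matrices
\[
  Q_s(\omega)=(1-s)e(\omega)+sQ(-T\omega),\qquad 0\le s\le1,
\]
are invertible for $|\omega|=1$.

Let $n$ be odd. First let $s$ increase from $0$ to $1$, and then let $T$
decrease to $0$. This deforms $e(\omega)$ into the constant $Q(0)$, contrary
to (B).

Let $n$ be even. Both $Q(z)$ and $e(\omega)$ anticommute with $e_{n+1}$. On the
sphere $\{(\omega,t)\in\R^n\times\R:|\omega|^2+t^2=1\}$ consider
$Q_s(\omega)+te_{n+1}$. Its square is $Q_s(\omega)^2+t^2$, so it is invertible
for $t\ne0$. It is also invertible for $t=0$, where $|\omega|=1$. Hence
$e(\omega)+te_{n+1}$ is homotopic to $Q(-T\omega)+te_{n+1}$. The invertible
matrices $Q(-sT\omega)+ste_{n+1}$ join the latter family to $Q(0)$. This again
contradicts (B).
\end{proof}

\subsection{From roots to eigenvalue bounds}

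\begin{lemma}\label{reduction}
Let $\gamma>0$. Suppose that for some profile $g$,
\begin{equation}\label{key}
  q_{1+\gamma}(Gu)\le(1+\kappa)\,q_1(u)\qquad\forall u\in H^1(\R^n;\C^N).
\end{equation}
Then $K_n\le1+\gamma$.
\end{lemma}
\begin{proof}
Fix $\Omega$ and $k$, and dilate $\Omega$ so that $\lambda_k=1$. Let $\cL$ be
spanned by the first $k$ eigenfunctions. By Lemma~\ref{root} we may translate
$\Omega$ so that $0\in\Spec_G(\cL)$. Let $u\in\cL^N$ be a corresponding null
vector. Then $Gu\ne0$, and its components lie in $H^1_0(\Omega)$ and are
orthogonal to $\cL$. Moreover $q_1(u)\le0$. Thus
\[
  (\lambda_{k+1}-1-\gamma)\|Gu\|^2\le q_{1+\gamma}(Gu)\le(1+\kappa)q_1(u)\le0.
  \qedhere
\]
\end{proof}

\subsection{The angular energy}

\begin{lemma}\label{angular}
For all $u\in C^\infty(S;\C^N)$,
\[
  \int_S|\nabla_S(e(\omega)u)|^2\le(1+\kappa)\int_S|\nabla_Su|^2+(n-1)\int_S|u|^2 .
\]
\end{lemma}
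\begin{proof}
The left side is the quadratic form of $B=e(\omega)(-\Delta_S)e(\omega)$. Let
$D_j$ be the Cartesian components of $\nabla_S$. We have $\sum_j\omega_jD_j=0$
and
\[
  \Delta_S(\omega_ju)=\omega_j\Delta_Su-(n-1)\omega_ju+2D_ju .
\]
It follows that
\[
  B=-\Delta_S+(n-1)-2\sum_{i<j}e_ie_j(\omega_iD_j-\omega_jD_i).
\]
The operators $\omega_iD_j-\omega_jD_i$ generate rotations. So $B$ preserves
each space of $\C^N$-valued spherical harmonics of a fixed degree $l$, and it is
enough to consider $u$ in one of these spaces.

Then $e(\omega)u$ is a polynomial of degree at most $l+1$ with the same norm as
$u$. Hence $\langle Bu,u\rangle\le(l+1)(l+n-1)\|u\|^2$. Finally,
\[
  (l+1)(l+n-1)=l(l+n-2)+2l+(n-1),
\]
and $2l\le\kappa\,l(l+n-2)$ for every integer $l\ge0$.
\end{proof}

\section{Upper bounds for the ratio}\label{bounds}

\subsection{The radial profile}
Fix $R\in(0,j_\nu)$ such that $\eta:=\eta_\nu(R)>0$. Define
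$R_1\in(0,j_{\nu+1})$ and $\mu=\mu(R)$ by
\begin{equation}\label{mu}
  \eta_{\nu+1}(R_1)=\eta,\qquad 1+\mu=R_1^2/R^2 .
\end{equation}
Thus $R^2$ and $R_1^2$ are the lowest eigenvalues with angular momenta $0$ and
$1$ of the unit ball, under the Robin condition $\partial_ru+(\nu+\eta)u=0$.
For $0<r\le R$ put
\[
  \phi(r)=r^{-\nu}J_\nu(r),\qquad
  g(r)=\frac{J_\nu(R)}{J_{\nu+1}(R_1)}\,\frac{J_{\nu+1}(R_1r/R)}{J_\nu(r)},
\]
and let $g(r)=1$ for $r\ge R$. Both $\phi$ and $g(r)/r$ extend to smooth
positive functions on $[0,R]$. By \eqref{mu}, $g'(R)=0$, so $g'$ is Lipschitz on
$[0,\infty)$. On $(0,R)$, Bessel's equation gives
\begin{equation}\label{ode}
  \phi''+\frac{n-1}r\phi'=-\phi,\qquad
  g''+\frac{n-1}rg'+2\frac{\phi'}{\phi}g'=\Big(\frac{n-1}{r^2}-\mu\Big)g .
\end{equation}

The function $r^{n-1}\phi^2g'$ vanishes at $0$ and at $R$. By \eqref{ode}, its
derivative has the sign of the decreasing function $(n-1)r^{-2}-\mu$. Hence
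$g'\ge0$, and $g$ is a profile.

\begin{lemma}\label{moment}
We have $\mu\le n/M$, where
\begin{equation}\label{M}
  M=\frac23(\nu^2-1)+\frac{R^2}{3}\Big(1+\frac{2(1+\eta)}{\eta^2+R^2-\nu^2}\Big)>0 .
\end{equation}
\end{lemma}
\begin{proof}
Integration by parts, \eqref{ode} and $g'(R)=0$ yield
\[
  0\le\int_0^R\Big(1-\frac{rg'}{g}\Big)^2\phi^2\dd m=\int_0^R(n-\mu r^2)\phi^2\dd m .
\]
Write $J=J_\nu$, so that $\phi^2\dd m=rJ^2\dd r$. It remains to check that
$M=\int_0^Rr^3J^2\dd r\big/\int_0^RrJ^2\dd r$. For
$E=r^2J'^2+(r^2-\nu^2)J^2$, Bessel's equation gives
\[
  E'=2rJ^2,\qquad (r^2E-2r^3JJ'+2r^2J^2)'=6r^3J^2-4(\nu^2-1)rJ^2 .
\]
Integrate these identities over $(0,R)$ and use $RJ'(R)=-\eta J(R)$.
\end{proof}

The next lemma will control the region $r>R$.

\begin{lemma}\label{halfline}
Let $\eta>0$ and $\alpha,\beta\in\R$, and put $\tau=\max\{0,\eta^2-\alpha\}$. If
\begin{equation}\label{cond}
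  \eta\tau+\frac{\tau^2}{2\eta}\le\beta,
\end{equation}
then for every $F\in C_c^\infty([0,\infty);\C^N)$,
\[
  \int_0^\infty\big(|F'|^2+(\alpha+\beta(e^{2t}-1))|F|^2\big)\dd t\ge\eta|F(0)|^2 .
\]
\end{lemma}
\begin{proof}
Let $w(t)=(\eta^2+2\eta\tau t)^{1/2}$. Its derivative $w'=\eta\tau/w$ is convex,
so $w'(t)\ge\tau-\tau^2t/\eta$. Note that \eqref{cond} forces $\beta\ge0$. Thus
\[
  w^2-w'\le\eta^2-\tau+\Big(2\eta\tau+\frac{\tau^2}{\eta}\Big)t
  \le\alpha+2\beta t\le\alpha+\beta(e^{2t}-1).
\]
The conclusion follows from
\[
  0\le\int_0^\infty|F'+wF|^2\dd t
  =\int_0^\infty\big(|F'|^2+(w^2-w')|F|^2\big)\dd t-\eta|F(0)|^2 .\qedhere
\]
\end{proof}

\subsection{Main results}

\begin{theorem}\label{criterion}
Let $0<R<j_\nu$ with $\eta=\eta_\nu(R)>0$. Let $\gamma>0$ satisfy
$\gamma\ge\mu(R)$, and put
\[
  \beta=\Big(\frac{(n-1)\gamma}{2}-1\Big)R^2,\qquad
  \alpha=\nu^2-\frac{(n-1)^2}{2}+\beta,\qquad \tau=\max\{0,\eta^2-\alpha\}.
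\]
If \eqref{cond} holds, then $\lambda_{k+1}\le(1+\gamma)\lambda_k$ for every
bounded open set $\Omega\subset\R^n$ and every $k\ge1$.
\end{theorem}
\begin{proof}
We verify \eqref{key} for the profile constructed above. By density, we may take
$u\in C_c^\infty(\R^n;\C^N)$. The matrix $e(\omega)$ is unitary and independent
of $r$. So the radial part of $\|\nabla(Gu)\|^2$ is
\[
  \int_S\int_0^\infty|\partial_r(gu)|^2\dd m
  =\int_S\int_0^\infty\Big(g^2|\partial_ru|^2
   -g\Big(g''+\frac{n-1}rg'\Big)|u|^2\Big)\dd m .
\]
We estimate the angular part by Lemma~\ref{angular}. After dropping the
non-negative term $(1+\kappa)(1-g^2)r^{-2}|\nabla_Su|^2$, we get
\begin{equation}\label{rays}
  (1+\kappa)q_1(u)-q_{1+\gamma}(Gu)
  \ge\int_S\int_0^\infty\big(p|\partial_ru|^2+V|u|^2\big)\dd m ,
\end{equation}
where $p=1+\kappa-g^2\ge\kappa$ and
\[
  V=g\Big(g''+\frac{n-1}rg'-\frac{n-1}{r^2}g\Big)+(1+\gamma)g^2-(1+\kappa).
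\]
We show that the inner integral in \eqref{rays} is non-negative for each
$\omega$. Write $f(r)=u(r\omega)$.

On $(0,R)$, \eqref{ode} gives
\[
  V=p'\frac{\phi'}{\phi}-p+(\gamma-\mu)g^2\ge\frac{(r^{n-1}p\phi')'}{r^{n-1}\phi}.
\]
Expand the non-negative integral $\int_0^Rp\,|f'-f\phi'/\phi|^2\dd m$ and
integrate the mixed term by parts. Since $p(R)=\kappa$ and
$R\phi'(R)/\phi(R)=-\nu-\eta$, we find that
\begin{equation}\label{inner}
  \int_0^R\big(p|f'|^2+V|f|^2\big)\dd m\ge-\kappa(\nu+\eta)R^{n-2}|f(R)|^2 .
\end{equation}

On $(R,\infty)$ we have $p=\kappa$ and $V=\gamma-\kappa-(n-1)r^{-2}$. Substitute
$r=Re^t$ and $f(r)=r^{-\nu}F(t)$. Then $|F(0)|^2=R^{n-2}|f(R)|^2$ and
\[
  \int_R^\infty|f'|^2\dd m=\int_0^\infty|F'-\nu F|^2\dd t
  =\nu|F(0)|^2+\int_0^\infty\big(|F'|^2+\nu^2|F|^2\big)\dd t .
\]
Moreover $|f|^2\dd m=r^2|F|^2\dd t$ and
$\nu^2+\kappa^{-1}r^2V=\alpha+\beta(e^{2t}-1)$. By Lemma~\ref{halfline},
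\[
  \int_R^\infty\big(p|f'|^2+V|f|^2\big)\dd m\ge\kappa(\nu+\eta)R^{n-2}|f(R)|^2 .
\]
Adding this to \eqref{inner} proves \eqref{key}, and Lemma~\ref{reduction}
applies.
\end{proof}

\begin{theorem}\label{main}
For all sufficiently large $n$,
\[
  K_n\le1+\frac4n-\frac{6.5}{n^{5/3}}
  \qquad\text{and}\qquad
  K_n-\rho_n\le0.17\Big(1+\frac4n-\rho_n\Big).
\]
\end{theorem}
\begin{proof}
Let $s=1.58$ and
\[
  \theta=\frac{\Ai'(-s)}{\Ai(-s)},\qquad b=s+\frac{\theta}{s+\theta^2}.
\]
The Maclaurin series \cite[10.4.2]{AS} gives $\Ai(-s)=0.43730$ and
$\Ai'(-s)=0.36475$, with errors below $10^{-5}$. Hence
\begin{equation}\label{numbers}
  0.834<\theta<0.835,\qquad 1.946<b<1.947 .
\end{equation}

Put $\delta=(2\nu^2)^{-1/3}$, and note that $1/n=o(\delta)$. Choose
\[
  R=\nu(1+s\delta)=\nu+s(\nu/2)^{1/3}.
\]
Since $s<a$, we have $R<j_\nu$ for large $n$. By \cite[9.3.23, 9.3.27]{AS},
\[
  J_\nu(R)\sim(2/\nu)^{1/3}\Ai(-s),\qquad J_\nu'(R)\sim-(2/\nu)^{2/3}\Ai'(-s).
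\]
Thus $\delta\eta\to\theta$. Also $\delta^2(R^2-\nu^2)\to s$. Substitution in
\eqref{M} gives
\[
  M=\nu^2\big(1+\tfrac23b\delta+o(\delta)\big).
\]
Take $\gamma=n/M$. Then $\gamma\ge\mu$ by Lemma~\ref{moment}, and
\begin{equation}\label{gamma}
  \gamma=\frac4n\big(1-\tfrac23b\delta+o(\delta)\big)
  =\frac4n-\frac{2^{10/3}b}{3}\,n^{-5/3}+o(n^{-5/3}).
\end{equation}

The parameters of Theorem~\ref{criterion} become
\[
  \beta=\nu^2\big(1+(2s-\tfrac43b)\delta+o(\delta)\big),\qquad
  \alpha=\beta-\nu^2+O(\nu).
\]
As $\nu^2\delta^3=\frac12$, it follows that
\[
  \delta^3\beta\to\tfrac12,\qquad \delta^2\alpha\to s-\tfrac23b,\qquad
  \delta^2\tau\to\tau_0:=\theta^2-s+\tfrac23b .
\]
Here $0<\tau_0<0.42$ by \eqref{numbers}. Therefore
\[
  \delta^3\Big(\eta\tau+\frac{\tau^2}{2\eta}\Big)
  \to\theta\tau_0+\frac{\tau_0^2}{2\theta}<0.46<\frac12,
\]
and \eqref{cond} holds for large $n$. So $K_n\le1+\gamma$. The two assertions
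follow from \eqref{gamma} and \eqref{ball}, because $2^{10/3}b/3>6.53$ and
$b/a>0.832$.
\end{proof}

\begin{remark}
Theorems~\ref{criterion} and~\ref{main} also bound the consecutive ratios of
$-\Delta+W$ on $\Omega$, for any bounded potential $W\ge0$. Indeed
$W|Gu|^2\le(1+\kappa)W|u|^2$, so \eqref{key} persists when $W$ is added to both
forms.
\end{remark}

\begin{remark}
We have $1+\mu(R)\to\rho_n$ as $R\to j_\nu$, but \eqref{cond} fails near this
limit. The cause is the boundary term in \eqref{inner}, which would vanish if
Lemma~\ref{angular} held with $\kappa=0$. This is why our argument stops short
of the conjecture.
\end{remark}

\section{Numerical applications}\label{numerics}

Theorem~\ref{criterion} requires only two values of quotients of Bessel
functions. Indeed, $\gamma\ge\mu(R)$ holds whenever $R\sqrt{1+\gamma}<j_{\nu+1}$
and
\[
  \tilde\eta:=\eta_{\nu+1}\big(R\sqrt{1+\gamma}\big)\ge\eta .
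\]
These values can be found from the continued fraction
$w_\nu=r^2/(2\nu+2-w_{\nu+1})$, where $w_\nu=\nu+\eta_\nu(r)$.

The table below indicates that the bound is already effective in moderate
dimensions. Its entries are rounded evaluations, and no proof in this paper
depends on them.
\[
\begin{array}{c|c|cc|cc|ccc}
 n & R^2 & \eta & \tilde\eta & \eta\tau+\tau^2/(2\eta) & \beta & \rho_n & 1+\gamma & 1+4/n\\
\hline
 6 & 14.5 & 1.91 & 1.92 & 8.4 & 9.1 & 1.543 & 1.650 & 1.667\\
10 & 38 & 2.80 & 2.82 & 24.4 & 26.1 & 1.336 & 1.375 & 1.400\\
20 & 138 & 4.70 & 4.73 & 99.9 & 105.8 & 1.175 & 1.186 & 1.200
\end{array}
\]

\section{Strict inequality in every dimension}

Finitely many dimensions are not covered by Theorem~\ref{main}. We treat them by
compactness, starting from a version of Example~\ref{ex1} with a remainder.

\begin{lemma}\label{remainder}
Suppose that $\lambda_k=1$ and $\lambda_{k+1}=1+\gamma>1$. Let $u$ be a real
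normalised eigenfunction for $\lambda_k$. There exist
$w,\zeta\in H^1_0(\Omega;\R^n)$ such that
\begin{gather}
  \|2\nabla u+\gamma w\|^2+\gamma\|\nabla\zeta\|^2\le4-n\gamma,\label{rem1}\\
  \|w\|^2\le4\gamma^{-2},\qquad \|\nabla w\|^2\le4\gamma^{-1}+4\gamma^{-2},\label{rem2}\\
  \int\nabla(w_j-\zeta_j)\cdot\nabla\varphi=(1+\gamma)\int w_j\varphi
  \qquad\forall\varphi\in H^1_0(\Omega),\ 1\le j\le n.\label{rem3}
\end{gather}
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto the span of the first $k$
eigenfunctions. Put
\[
  w_j=(I-P)(x_ju),\qquad \zeta_j=w_j-(1+\gamma)A^{-1}w_j .
\]
Then \eqref{rem3} holds. For $E\ge1+\gamma$ we have
$(E-1-\gamma)^2/E\le E-1-\gamma$. So the spectral theorem gives
\[
  \|\nabla\zeta\|^2\le q_{1+\gamma}(w)=\sigma-\gamma\|w\|^2,\qquad \sigma:=q_1(w).
\]
From $(A-1)x_ju=-2\partial_ju$ we obtain $\sigma=-2\langle\nabla u,w\rangle$ and
$q_1(x_ju)=1$. Since $q_1(Px_ju)\le0$, also $\sigma\ge n$. Therefore
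\[
  \|2\nabla u+\gamma w\|^2+\gamma\|\nabla\zeta\|^2
  \le4-2\gamma\sigma+\gamma^2\|w\|^2+\gamma(\sigma-\gamma\|w\|^2)=4-\gamma\sigma .
\]
This proves \eqref{rem1}. It also shows that
$\gamma\|w\|^2\le\sigma\le4/\gamma$, which gives \eqref{rem2}.
\end{proof}

\begin{theorem}\label{strict}
For every $n\ge3$ we have $K_n<1+4/n$.
\end{theorem}
\begin{proof}
Suppose otherwise. Then there is a sequence of sets and indices as in
Lemma~\ref{remainder} along which $\gamma\to4/n$. We suppress the label of the
sequence. Choose $\varepsilon>0$ with $4-n\gamma\le\varepsilon\to0$, and let
\[
  D=u^2+|w|^2+|\nabla w|^2
   +\varepsilon^{-1}\big(|2\nabla u+\gamma w|^2+|\nabla\zeta|^2\big).
\]
The integrals $\int D$ are bounded along the sequence. Hence there are a fixed
constant $C$ and, for each term, a point $y\in\R^n$ such that
\[
  \int e^{-|x-y|}D(x)\dd x<C\int_{|x-y|<1}u^2\dd x .
\]
Indeed, for large $C$ this inequality holds after integration in $y$.

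Translate $y$ to the origin. Multiply $u$, $w$ and $\zeta$ by a common constant
so that $\int_{|x|<1}u^2=1$. On every fixed ball, $u$ and $w$ are now bounded in
$H^1$, while $2\nabla u+\gamma w$ and $\nabla\zeta$ tend to zero in $L^2$. Along
a subsequence, $w\to Y$ weakly in $H^1_{\rm loc}(\R^n)$ and strongly in
$L^2_{\rm loc}(\R^n)$. It follows, along a further subsequence, that $u\to U$
strongly in $H^1_{\rm loc}(\R^n)$. The limits satisfy
\[
  \int_{|x|<1}U^2=1,\qquad \nabla U=-\frac2nY .
\]
In particular $U\in H^2_{\rm loc}(\R^n)$.

For $\chi\in C_c^\infty(\R^n)$, the function $\chi u$ belongs to
$H^1_0(\Omega)$. Use it to test the eigenvalue equation for $u$ and equation
\eqref{rem3}. Since $\chi u\to\chi U$ strongly in $H^1$, we obtain
\begin{gather}
  \int\nabla U\cdot\nabla(\chi U)=\int\chi U^2,\label{lim1}\\
  \int\nabla Y_j\cdot\nabla(\chi U)=\Big(1+\frac4n\Big)\int\chi UY_j .\label{lim2}
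\end{gather}

By \eqref{lim1}, $U(\Delta U+U)=0$ almost everywhere. The first and second
derivatives of an $H^2_{\rm loc}$ function vanish almost everywhere on its zero
set. Hence $\Delta U+U=0$ on all of $\R^n$. So $U$ is smooth and $-\Delta Y=Y$.
Now \eqref{lim2} gives $UY=0$, that is, $\nabla(U^2)=0$. Thus $U$ is constant,
and $U=-\Delta U=0$. This contradicts its normalisation.
\end{proof}

\begin{corollary}
There are absolute constants $0<c<C$ for which \eqref{order} holds. Moreover,
\[
  6.5\le\liminf_{n\to\infty}n^{5/3}\Big(1+\frac4n-K_n\Big)
  \le\limsup_{n\to\infty}n^{5/3}\Big(1+\frac4n-K_n\Big)<7.86 .
\]
\end{corollary}
\begin{proof}
The upper bounds follow from $K_n\ge\rho_n$ and \eqref{ball}. The lower bounds
follow from Theorem~\ref{main} for large $n$, and from Theorem~\ref{strict} for
the finitely many remaining dimensions.
\end{proof}

\end{document}
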